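# Lagrangian homotopy spheres and orbits of period two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, finite-dimensional proof of Abouzaid's theorem that a Lagrangian homotopy sphere in $T^*S^{4k+1}$ bounds a parallelisable manifold. The gluing theory of holomorphic discs is replaced by the fact that a gradient flow has no orbits of period two. The proof works in every dimension $m\ge5$ with $m\not\equiv2,3\pmod 8$.

## 1. Introduction

**Theorem.** *Let $m\ge5$ and $m\not\equiv 2,3\pmod 8$. Every homotopy sphere $L$ that embeds as a Lagrangian in $T^*S^m$ bounds a compact parallelisable manifold.*

Since the case $m=1$ is trivial, this contains Abouzaid's theorem [A], which is the case $m=4k+1$. For even $m$ it says that $L$ is diffeomorphic to $S^m$, because $bP_{m+1}=0$ [KM].

**Previous results.** Abouzaid builds the bounding manifold from moduli spaces of holomorphic discs, and most of his paper is gluing analysis. Ekholm, Kragh and Smith [EKS] treat $m=4k-1$ by a similar method.

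Later arguments start from the work of Abouzaid, Courte, Guillermou and Kragh [ACGK]. They show, in every dimension, that the class of $L$ in $\operatorname{coker}J$ is a multiple of the Hopf element $\eta$ [AACK, AG, PS]. The shortest account is Álvarez-Gavela's [AG]. This conclusion is weaker than Abouzaid's already for $m=9$, where $\eta\varepsilon\notin\operatorname{im}J$. I know of no earlier alternative proof of the full theorem.

**What is new.** A generating family presents $L$ as the fibrewise critical set of a function on a bundle whose fibres are homotopy equivalent to spheres (§2). The fibrewise Euler characteristic of this bundle is a stable cohomotopy class $1+\alpha$, where $\alpha\in\pi_m^s$ is the framed bordism class of $L$. We prove two new statements.

1. The absence of orbits of period two forces $\binom{1+\alpha}{2}=0$ (§3).
2. The operation $\alpha\mapsto\binom{1+\alpha}2$ is injective on the homotopy groups of the 2-local space $\operatorname{Cok}J$ (§4).

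The theorem follows in a few lines (§5). As far as I know, its even-dimensional case was previously known only when $\eta\,\pi^s_{m-1}\subset\operatorname{im}J$.

**Inputs and credit.** Beyond textbook topology we use the results stated as (Q1)–(Q8). All predate [A], and none concerns the smooth structure of a Lagrangian.

The doubling construction in §2 is due to Guillermou [Gu] and, for generating families, to [ACGK]. The rank argument there goes back to [FSS]. The formula $\alpha=\eta\theta$ in §3 is due to Bökstedt and Waldhausen [BW] and is the basis of [AG]. We reprove these. The equivariant trace in §3 is the first stage of the cyclotomic trace [BHM]. Section 4 is in the style of Priddy's splitting theorems [P].

**A remark on [A].** In §2.4 of the arXiv text, parallelisability rests on the claim that the sphere bundle of $(c_u\cup u)^*T\mathbb{CP}^{n-1}\otimes\mathcal O(1)$ over $S^2$ is trivial for odd $n$. That vector bundle has complex rank $n-1$, so its Chern number is $-n\pm(n-1)$, which is always odd. I have therefore been unable to verify that step as written. Nothing below depends on [A].

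## 2. A generating family of rank one

Let $M=S^m$ and let $\pi\colon L\to M$ be the projection. As $L$ is exact, it lifts to a Legendrian $\Lambda$ in $(J^1M,\,dz-p\,dx)$. After rescaling, $|z|<1$ on $\Lambda$. Write $\Lambda+t$ for its translate in the $z$-direction.

A *generating family* over a manifold $B$ is a function $F(x,v)$ on an open subset of $B\times\mathbb R^N$ such that $0$ is a regular value of $\partial_vF$. It generates the Legendrian immersion
$$\Sigma_F=\{\partial_vF=0\}\to J^1B,\qquad (x,v)\mapsto(x,\partial_xF,F).$$
It is *linear at infinity* if it is defined on all of $B\times\mathbb R^N$ and equals $v_1$ outside a compact set.

For Legendrian immersions of closed manifolds, with $B$ closed, we quote:

**(Q1)** (Giroux, Latour [Gi, La].) If the stable Gauss map to $U/O$ is null-homotopic, the immersion has a generating family.

**(Q2)** (Chekanov [Ch]; see [EG].) Having a generating family linear at infinity is preserved by compactly supported contact isotopies of $J^1B$.

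**Proposition 2.1.** *$\Lambda$ has a generating family.*

For $m\equiv0,4,6,7\pmod 8$ this follows from (Q1), since $\pi_m(U/O)=0$. For $m=4k+1$ it is contained in [ACGK, Theorem E]. We give a short direct proof in §6, so that we do not rely on that paper.

**Lemma 2.2.** *If a closed immersed Legendrian $\Lambda'$ over a closed manifold $B$ has a generating family, then $\Lambda'\sqcup(\Lambda'+\epsilon)$ has one linear at infinity for all small $\epsilon>0$.*

*Proof.* Let $f$ generate $\Lambda'$. Take $\beta$ compactly supported in the domain of $f$ and equal to $1$ near $\Sigma_f$. Replace $f$ by a compactly supported function on $B\times\mathbb R^N$ that agrees with it near $\operatorname{supp}\beta$.

Choose $g\in C_c^\infty(\mathbb R)$ so that $w+g(w)$ has exactly two critical points, both nondegenerate, with values $0$ and $1$. Choose $b\in C_c^\infty(\mathbb R)$ equal to $1$ near $\operatorname{supp}g$, with $|b'|\max|f|<\epsilon$. Put
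$$F(x,v,w)=b(w)f(x,v)+\epsilon\big(w+\beta(x,v)g(w)\big).$$
This equals $\epsilon w$ outside a compact set. At a fibrewise critical point we have $w\in\operatorname{supp}g$, $\beta\neq0$ and $\partial_vf=-\epsilon g\,\partial_v\beta$. For small $\epsilon$ such a point lies where $\beta\equiv1$, and there $F=f+\epsilon(w+g(w))$. ∎

**Lemma 2.3.** *There is a smooth family of compactly supported contact Hamiltonians $H_t$ on $J^1M$, for $0<t\le10$, with $H_t=0$ near $\Lambda$, $H_t=1$ near $\Lambda+t$, and $|\partial_pH_t|=O(t^{-1/2})$.*

*Proof.* Since $L$ is embedded and exact, Weinstein's theorem identifies a neighbourhood of $L\times\mathbb R$ with a subset $\{|p'|<r\}$ of $(J^1L,\,dz'-p'dx')$. The identification preserves contact forms and takes $\Lambda+t$ to $\{p'=0,\ z'=t\}$. Put
$$H_t=h(z'/t)\,b(|p'|^2/t).$$
Here $h$ has compact support, vanishes near $0$ and equals $1$ near $1$. The function $b$ equals $1$ near $0$ and is supported in $[0,r^2/10)$.

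On the support of $H_t$ we have $|p'|=O(t^{1/2})$. So the components $\dot x'=-\partial_{p'}H_t$ and $\dot p'=\partial_{x'}H_t+p'\partial_{z'}H_t$ of the contact vector field are $O(t^{-1/2})$. As $x$ is a smooth function of $(x',p')$, the same holds for $\dot x=-\partial_pH_t$. ∎

The flow of $H_t$ from time $\epsilon$ to time $10$ fixes $\Lambda$ and carries $\Lambda+\epsilon$ to $\Lambda+10$. By Proposition 2.1, Lemma 2.2 and (Q2), $\Lambda\sqcup(\Lambda+10)$ has a generating family $F$ linear at infinity. For large $\varrho$ put
$$W_x=\{v:\ |F(x,v)|\le1,\ |(v_2,\dots,v_N)|\le\varrho\},\qquad \partial_-W_x=W_x\cap\{F=-1\}.\tag{1}$$
Since $\pm1$ are regular values of every $F_x$, these form a smooth bundle of compact cobordisms over $M$. The fibrewise critical set of $F$ in $W$ is a copy of $L$.

**Lemma 2.4.** *The total homology $H_*(W_x,\partial_-W_x;\mathbb Z)$ is $\mathbb Z$.*

*Proof.* It suffices to show that $A=H_*(W_x,\partial_-W_x;\Bbbk)$ is one-dimensional for every field $\Bbbk$. Consider
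$$\delta(x,v,v')=F(x,v)-F(x,v').$$
Its derivatives are bounded, and its fibrewise gradient has norm at least $1$ outside a compact set. So Morse theory applies to it.

As $L$ is embedded, the critical points of $\delta$ with values in $[-15,-5]$ form one Morse–Bott copy of $L$, obtained by pairing each point of $\Lambda$ with its translate. Hence the pair $(\{\delta\le-5\},\{\delta\le-15\})$ has the homology of $S^m$, shifted in degree.

The values $-5$ and $-15$ are regular for every $\delta_x$, so this pair is a fibre bundle over $M$. Over a regular value $x$ of $\pi$, the Morse complex of the fibre is the tensor product of the complexes of $F_x$ in $[-1,1]$ and of $-F_x$ in $[-11,-9]$. The fibre therefore has homology $A\otimes A'$ for some finite-dimensional graded space $A'$.

In the Serre spectral sequence $E^2=H_*(S^m)\otimes A\otimes A'$, the classes of lowest and highest degree survive. Their degrees must differ by $m$, so $A\otimes A'$ lies in a single degree. The spectral sequence then degenerates, and $\dim(A\otimes A')=1$. ∎

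## 3. The binomial relation

Let $\Gamma=\mathbb Z/2$. For a space $Y$ with trivial action, write $\omega^0(Y)\subset\omega^0_\Gamma(Y)$ for the unreduced stable cohomotopy ring and its equivariant version. Their elements are represented by families, indexed by $Y$, of self-maps of a representation sphere $S^V$. Let $u\colon\omega_\Gamma^0\to\omega^0$ forget the action.

Let $\operatorname{Nm}(a)=a\wedge a$, with $\Gamma$ exchanging the factors. If $[\Gamma]$ denotes the class of the free orbit, then
$$\operatorname{Nm}(a+b)=\operatorname{Nm}a+\operatorname{Nm}b+[\Gamma]\,ab.\tag2$$

**(Q3)** (Segal, tom Dieck [Sg, tD].) There is a natural additive splitting
$$\omega_\Gamma^0(Y)=\omega^0(Y)\oplus\{Y_+,B\Gamma_+\}.$$
For a closed manifold $Y$ it has the following description. Each class has a representative $a\colon Y\times S^V\to S^V$, transverse to $0$, with zero set $Z_0\sqcup Z_1$. Near $Z_0\subset Y\times V^\Gamma$ the map is the product of $a^\Gamma$ with an identity map, and $\Gamma$ acts freely on $Z_1$. The two components are the bordism classes over $Y$ of $Z_0$ and of $Z_1/\Gamma\to B\Gamma$, framed by the derivative of $a$.

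Define the additive map $c\colon\omega^0_\Gamma(Y)\to\omega^0(Y)$ by $c(a)=[Z_1/\Gamma]$. That is, project to the second summand and collapse $B\Gamma$. Then $c$ vanishes on $\omega^0(Y)$.

The *binomial operation* is $\lambda=c\circ\operatorname{Nm}$. It sends the class of a finite covering to the class of its covering of two-element subsets, so one should read $\lambda(a)$ as $\binom a2$. By (2),
$$\lambda(a+b)=\lambda(a)+\lambda(b)+ab.\tag3$$

**(Q4)** (The fibrewise Lefschetz–Hopf theorem [DP, CJ]; equivariantly, [U].) Consider a bundle of pointed finite $\Gamma$-complexes over $M$. A fibrewise pointed $\Gamma$-map $f$ from the bundle to itself has a trace $\operatorname{tr}f\in\omega^0_\Gamma(M)$, which depends $\omega^0_\Gamma(M)$-linearly on the stable homotopy class of $f$. Suppose that $f$ collapses a neighbourhood of the base section, and that its other fixed points have a neighbourhood which is open in a $\Gamma$-vector bundle. Then $\operatorname{tr}f$ is the Pontryagin–Thom class of $\mathrm{id}-f$ near those points. The same holds without the group.

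Let $\nu$ be a vector bundle over $M$ of rank at least $2$, and form the fibrewise smash product
$$E=(W/\partial_-W)\wedge\big(D(\nu)/S(\nu)\big).$$
By Lemma 2.4 its fibres are homotopy equivalent to spheres. Adding a trivial line to $\nu$ if necessary, we assume they are equivalent to $S^{2j}$. Up to fibrewise homotopy equivalence, $E$ is then glued along the equator $Y=S^{m-1}$ by a based family $g$ of self-equivalences of $S^{2j}$. Write
$$g=1+\theta\in\omega^0(Y),\qquad\theta\in\pi^s_{m-1}.$$

Let $f\colon E\to E$ be the time-$\epsilon$ map of the negative fibrewise gradient flow of $F-|e|^2$, where $e\in\nu$ and $\epsilon$ is small. Trajectories that reach the base point stay there. The map $f$ is homotopic to the identity and collapses a neighbourhood of the base section. Its other fixed points form the copy of $L$. Near them $X=\mathrm{id}-f$ is $C^1$-small and vanishes transversally.

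By (Q4), the class
$$\chi=\operatorname{tr}f=1+\alpha\in\omega^0(M)=\mathbb Z\oplus\pi_m^s$$
is represented by $L\to M$. Giving $M$ its bounding framing, we see that **$\alpha$ is the bordism class of $L$ with some stable framing**.

**Proposition 3.1.** *We have $\alpha+\lambda(\alpha)=0$ and $\alpha=\eta\theta$.*

*Proof.* Let $\tau$ be the swap of the fibrewise smash square $E\wedge E$. This is a bundle of homotopy representation spheres, so $\tau$ is stably multiplication by a scalar $\sigma\in\omega_\Gamma^0(M)$.

*Step 1: there are no orbits of period two.* The fixed points of $\tau\circ(f\wedge f)$ off the base section are the pairs $(v,v')$ with $v=f(v')$ and $v'=f(v)$. Since $f$ comes from a gradient flow, this forces $v=v'\in L$.

In coordinates $v=a+d$, $v'=a-d$, the map $\mathrm{id}-\tau\circ(f\times f)$ is
$$(a,d)\mapsto\Big(\tfrac12\big(X(a+d)+X(a-d)\big),\ \ 2d-\tfrac12\big(X(a+d)-X(a-d)\big)\Big).$$
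The linear homotopy to $(X(a),2d)$ is equivariant. It creates no new zeros, because its second component has norm at least $|d|$. Hence the trace of $\tau\circ(f\wedge f)$ is $\chi$, with trivial action.

By (Q4), the trace of $f\wedge f$ is $\operatorname{Nm}\chi$. Linearity of the trace gives
$$\chi=\sigma\cdot\operatorname{Nm}\chi.\tag4$$

*Step 2: a formula for $\sigma$.* Write $S^{2j}\wedge S^{2j}=S^V$ with $V=\mathbb R^{2j}\oplus\mathbb C^j$, where $\Gamma$ acts by $-1$ on $\mathbb C^j$. Let $R_s$ be multiplication by $e^{i\pi s}$ on $\mathbb C^j$, so that $R_1$ is the generator of $\Gamma$. For a family of $\Gamma$-maps $a_y\colon S^V\to S^V$ put
$$(Da)_{s,y}=R_s^{-1}a_yR_s.$$
This is periodic in $s\in S^1=\mathbb R/\mathbb Z$ and commutes with suspension. It therefore defines a map $D\colon\omega_\Gamma^0(Y)\to\omega^0_\Gamma(S^1\times Y)$.

The bundle $E\wedge E$ is glued by $h=g\wedge g$. An automorphism that is the identity over both hemispheres amounts to a homotopy $\gamma$ from $h$ to itself. If $\gamma$ is constant over the base point of $Y$, the scalar $\sigma'$ of the automorphism satisfies $\gamma=h\cdot q^*\sigma'$, where $q\colon S^1\times Y\to S^1\wedge Y=M$ is the collapse map.

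Over each hemisphere $\tau=R_1$. Deform it there to the identity through the maps $R_s$. The resulting $\gamma$ is the path $hR_s$ followed by the path $R_{1-s}h$. These are two sides of the square $(s,s')\mapsto R_{s'}^{-1}hR_s$, whose diagonal is $Dh$. So $Dh=h\cdot q^*\sigma$.

Both $h$ and $\sigma$ restrict to $1$ at a point. Writing $\sigma=1+\tilde\sigma$, the class $q^*\tilde\sigma$ is supported on the top cell, and we obtain
$$Dh=h+q^*\tilde\sigma.\tag5$$
Note that $q^*$ is injective, because $S^1\times Y$ splits stably.

*Step 3: $c(\tilde\sigma)=0$.* By (5), it is enough to show that $c(Da)$ is the pullback of $c(a)$ for every $a$. Take a representative $a$ as in (Q3). Then $Da$ has the same form, and its free zeros over $s$ are $R_s^{-1}Z_1$.

The map $R_s$ identifies this manifold with $Z_1$. It also identifies the normal data, since the derivative of $(Da)_s$ is $R_s^{-1}\circ da\circ R_s$. The monodromy around $S^1$ is $R_1\in\Gamma$, which acts trivially on both $Z_1/\Gamma$ and the bundle $(Z_1\times V)/\Gamma$. So the quotient of the free zero set of $Da$ is $S^1\times Z_1/\Gamma$, framed as the constant family over $S^1$. This is the pullback of $c(a)$.

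*Step 4: $u(\tilde\sigma)=\eta\theta$.* The maps $R_s$ trivialise the bundle $S(\mathbb C)\times_\Gamma V$. Thus $uD$ is the Borel construction
$$\omega_\Gamma^0(Y)\to\omega^0(S(\mathbb C)\times_\Gamma Y),$$
a ring homomorphism that is defined and natural for all $\Gamma$-spaces.

By (2), $h=1+[\Gamma]\theta+\operatorname{Nm}\theta$. The class $uD[\Gamma]$ is that of the connected double cover of $S^1$, namely $2+\eta$. The class $uD(\operatorname{Nm}\theta)$ is pulled back along the diagonal
$$S(\mathbb C)_+\wedge_\Gamma Y\to S(\mathbb C)_+\wedge_\Gamma(Y\wedge Y).$$
This map is null-homotopic, since its source has dimension $m$ and its target is $(2m-3)$-connected. Hence $uDh=1+2\theta+\eta\times\theta$, while $uh=1+2\theta$. Now apply (5).

*Step 5.* Products of reduced classes on $M$ vanish, so (4) reads
$$\alpha=\tilde\sigma+(\operatorname{Nm}\chi-1).$$
Applying $c$ gives $0=\lambda(1+\alpha)=\alpha+\lambda(\alpha)$. Applying $u$ gives $\alpha=\eta\theta+2\alpha$, so $\alpha=\eta\theta$. ∎

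## 4. The binomial operation on the cokernel of $J$

In this section spaces are localised at $2$, and homology has coefficients in $\mathbb F_2$. We identify $Q_0S^0$ with $SG=Q_1S^0$ by adding $1$. The operation $\lambda$ is induced by a self-map of $QS^0$. Let
$$\phi=\mathrm{id}+\lambda\colon Q_0S^0\to Q_0S^0.$$

Let $A_r=(\mathbb Z/2)^r$, so that $H^*(BA_r)=\mathbb F_2[t_1,\dots,t_r]$. Let $\rho_r\in\omega^0(BA_r)$ be the class of the universal covering.

**(Q5)** (The homology of $QS^0$ [Ma], [MM, Chs. 3, 6].) Under loop sum, $H=H_*(Q_0S^0)$ is a polynomial algebra of finite type. Pullback along the maps $\rho_r-2^r$ identifies the primitives of $H^*(Q_0S^0)$ with $\bigoplus_{r\ge1}I_r$. Here $I_r$ is the space of $GL_r(\mathbb F_2)$-invariant polynomials divisible by $t_1$.

**(Q6)** (Sullivan's splitting [MM, Ch. 5], [May, Ch. V].) There are a simply connected space $C=\operatorname{Cok}J$ with finite homotopy groups and a map $i\colon C\to SG$ with two properties. Its composite with the unit map $SG\to BO$ of real $K$-theory is null-homotopic. Its composite with $SG\to G/O$ is the inclusion of a factor in a splitting $G/O\simeq BSO\times C$.

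**Proposition 4.1.** *The map $\phi\circ i$ is injective on homotopy groups.*

We prove this by computing $\lambda_*$ on the space $P\subset H$ of primitives. It is convenient to treat primitives as tangent vectors.

For a commutative $\mathbb F_2$-algebra $R$, an *$R$-point* of a space is a choice of component together with an algebra map from its cohomology to $R$. By the Künneth theorem, the $R$-points of $QS^0$ form a commutative ring $\mathcal W(R)$ with an operation $\lambda$ satisfying (3). A class in $\omega^0(BA_r)$ gives a point with $R=\mathbb F_2[t_1,\dots,t_r]$.

Let $\varepsilon^2=0$. The kernel of $\mathcal W(R[\varepsilon])\to\mathcal W(R)$ is $\mathfrak t=\prod_nP_n\otimes R$, and $\lambda$ acts on it by $\lambda_*$. This ideal is killed by $2$. Its square is zero, because the product on $Q_0S^0\times Q_0S^0$ vanishes on both axes.

For a derivation $\partial$ of $R$, the algebra map $1+\varepsilon\partial$ sends $a\in\mathcal W(R)$ to a point $a+\partial a$ with $\partial a\in\mathfrak t$. It respects sums, products and $\lambda$. Hence $\partial\colon\mathcal W(R)\to\mathfrak t$ is a derivation, and (3) gives
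$$\partial(\lambda a)=\lambda_*(\partial a)+a\,\partial a.\tag6$$
Concretely, $a-\deg a$ is a group-like series $g_a\in\prod_n H_n\otimes R$, and $\partial a=g_a^{-1}\partial g_a$.

Let $\partial_j=\partial/\partial t_j$. Let $P^{(r)}\subset P$ be the span of the coefficients of the series $\partial_1\rho_r,\dots,\partial_r\rho_r$.

**Lemma 4.2.** *$P=\sum_{r\ge1}P^{(r)}$.*

*Proof.* Call the right side $P'$. It is closed under squaring in $H$. Indeed, for $\partial=t_j\partial_j$ we have $\partial^2=\partial$, so the series $y=g^{-1}\partial g$ satisfies $y^2=y+\partial y$.

Suppose that a primitive cohomology class $\xi$ annihilates $P'$, and let $\xi_r\in I_r$ be its components. Pairing $\xi$ with $\partial_j\rho_r$ gives $\partial_j\xi_r$. So all these derivatives vanish, and each $\xi_r$ is a square. Its square root is again in $I_r$. By (Q5), $\xi$ is a square, and so it annihilates $P$.

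Dually, every element of $P$ is congruent modulo $P'$ to a decomposable primitive. Such a primitive is a square $y^2$ [MiM, Prop. 4.21], and $y$ is primitive because $H\otimes H$ has no nilpotents. By induction on degree $y\in P'$, so $y^2\in P'$. ∎

Let $w\colon H\to\mathbb F_2$ be the ring homomorphism given by pairing with the total Stiefel–Whitney class, pulled back along the unit map. The unit map sends a covering $a$ to its permutation bundle $\mathbb R[a]$. Therefore
$$w(\partial a)=\partial\log w(\mathbb R[a]).$$

**Lemma 4.3.** *For each $n\ge2$ there are $p_n,p_n'\in P_n$ such that:*

*(a) $\lambda_*^eP_n\subset\operatorname{span}(p_n,p_n')$ for all large $e$;*

*(b) $w\circ\lambda_*=w$ on $P_n$, and $w(p_n)=w(p_n')=1$;*

*(c) $p_n+p_n'$ maps to zero in $H_n(G/O)$.*

*Proof.* Write $\langle v\rangle$ for the double cover with class $v\in H^1(BA_r)$. Then $\rho_r=\langle t_1\rangle\cdots\langle t_r\rangle$ and $\langle v\rangle^2=2\langle v\rangle$.

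(a) Let $r\ge2$. Then
$$\rho_r\,\partial_j\rho_r=\langle t_j\rangle\,\partial_j\langle t_j\rangle\prod_{l\ne j}\langle t_l\rangle^2=0,$$
because $2\mathfrak t=0$. Sorting the two-element subsets of $A_r$ by their difference gives $\lambda\rho_r=\sum_{x\neq0}[A_r/\{0,x\}]$. So (6) becomes
$$\lambda_*(\partial_j\rho_r)=\partial_j(\lambda\rho_r)=\sum_{x\ne0}\partial_j[A_r/\{0,x\}].\tag7$$
Each covering in the sum is a pullback of $\rho_{r-1}$. By the chain rule, $\lambda_*P^{(r)}\subset P^{(r-1)}$.

For $r=1$ define
$$p(t)=\partial_t\langle t\rangle=\sum_{n\ge1} p_nt^{n-1},\qquad p'(t)=\langle t\rangle\,p(t)=\sum_{n\ge1} p_n't^{n-1}.$$
Since $\lambda\langle t\rangle=1$, equation (6) gives $\lambda_*p(t)=p'(t)$. Equation (7) for $r=2$ reads
$$\lambda_*\big(\langle s\rangle\,p(t)\big)=p(t)+p(s+t).$$
Setting $s=t$ shows that $p_n'\in P^{(2)}$ and that $\lambda_*p'(t)=p(t)+p_1$. Thus $\lambda_*$ exchanges $p_n$ and $p_n'$ for $n\geq2$. Now (a) follows from Lemma 4.2.

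(b) Each nontrivial character of $A_r$ occurs once in $\mathbb R[\rho_r]$ and $2^{r-1}-1$ times in $\mathbb R[\lambda\rho_r]$. For $r\ge2$ the latter number is odd, so the two Stiefel–Whitney classes have the same logarithmic derivatives. By (7), $w\lambda_*=w$ on $P^{(r)}$ for $r\geq2$.

Also $w(p(t))=1/(1+t)$, so $w(p_n)=1$. Since $p_n'\in P^{(2)}$, we get $w(p_n')=w(\lambda_*p_n')=w(p_n)=1$. This also proves $w\lambda_*=w$ on the degree $n$ part of $P^{(1)}$.

(c) Put $b=\langle t\rangle-1$, so that $b^2=1$. The map $-\mathrm{id}$ of the regular representation of $\mathbb Z/2$ has degree $1$, and has degree $-1$ on the fixed line. It therefore represents $[\mathbb Z/2]-1$ in the Burnside ring. Since it is linear, $b\colon BA_1\to SG$ factors through $SO$.

Hence $b$, $b+\partial_tb$ and their product all come from points of $SO$. That product is
$$b\,(b+\partial_tb)=1+p(t)+p'(t).$$
Since $SO\to SG\to G/O$ is null-homotopic, (c) follows. ∎

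*Proof of Proposition 4.1.* Fix $d\geq2$. Let $e$ be a power of $2$ so large that (a) holds for $2\le n\le d+1$. On primitives,
$$\phi_*^e=(1+\lambda_*)^e=1+\lambda_*^e.$$
Let $x\in H_n(C)$ be primitive, with $2\le n\le d+1$. By (Q6), $w(i_*x)=0$. By (a) and (b), $\lambda_*^ei_*x$ is a multiple of $p_n+p_n'$. By (c), it vanishes in $G/O$. So the composite
$$C\xrightarrow{\ i\ }SG\xrightarrow{\ \phi^e\ }SG\to G/O\to C$$
is the identity on primitives of degree at most $d+1$.

A nonzero element of least degree in the kernel of a coalgebra map is primitive. The composite is therefore injective on $H_{\le d+1}(C)$, and hence bijective there. By Whitehead's theorem it is an isomorphism on $\pi_d(C)$. It factors through $\phi\circ i$, which proves the proposition. ∎

## 5. Proof of the theorem

The bundle $\nu$ in §3 was arbitrary, and changing it alters $\theta$ by an arbitrary element of $\operatorname{im}J$. Since $m-1\not\equiv1,2\pmod8$, the group $\pi_{m-1}(BSO)$ is torsion-free. By (Q6), the 2-primary part of $\pi_{m-1}^s$ therefore lies in $\operatorname{im}J+i_*\pi_{m-1}(C)$. Choose $\nu$ so that the 2-primary part of $\theta$ is $i_*\gamma$ for some $\gamma\in\pi_{m-1}(C)$.

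By Proposition 3.1,
$$\alpha=\eta\theta=i_*(\gamma\circ\eta)\qquad\text{and}\qquad\phi_*\alpha=0.$$
Proposition 4.1 gives $\alpha=0$. Thus $L$ bounds a compact, connected, stably parallelisable manifold. Having nonempty boundary, this manifold is parallelisable [KM, §3]. ∎

## 6. Proof of Proposition 2.1 for $m=4k+1$

The strategy is that of [ACGK]. We replace their twisted generating functions by ordinary ones over a space of broken geodesics.

**(Q7)** (Seidel [Se], also quoted in [A].) The projection $\pi\colon L\to M$ has degree $\pm1$, so it is a homotopy equivalence.

**(Q8)** (Igusa [I, Theorem 6.8].) Suppose a smooth bundle of compact oriented cobordisms over $S^{4k}$ has a fibrewise Morse function with distinct critical values. Let $\xi_j$ be the negative bundles of its critical points, of ranks $i_j$. The higher torsion of the bundle is then a nonzero multiple of $\sum_j(-1)^{i_j}\operatorname{ch}_{2k}(\xi_j\otimes\mathbb C)$. In particular, if the bundle is trivial, then
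$$\sum_j(-1)^{i_j}[\xi_j]=0\quad\text{in }\widetilde{KO}(S^{4k})\cong\mathbb Z.\tag8$$

*Step 1: broken geodesics.* Give $M$ the unit round metric. Choose a regular value $x_\infty$ of $\pi$ over which the points of $\Lambda$ have distinct heights $z$. This is possible because distinct sheets have distinct differentials. Let $x_0=-x_\infty$.

By Lemma 2.3, $R=\int_0^{10}\sup|\partial_pH_t|\,dt$ is finite. Fix $n>\max(2R,7)$. Put $B=M^n$ and
$$B_\mu=\{(x_1,\dots,x_n):\ d(x_{i-1},x_i)<\mu\ \text{ for }1\le i\le n\}.$$
The set $B_3$ is contractible. So there is a null-homotopic map $\kappa\colon B\to M$, transverse to $\pi$, that equals $x_n$ on $B_2$.

The pullback $\Lambda_B=B\times_M\Lambda$ is a closed immersed Legendrian in $J^1B$. Stable Gauss maps are preserved by transverse symplectic reduction, so that of $\Lambda_B$ factors through $\Lambda_B\to\Lambda$. This map is null-homotopic by (Q7). By (Q1) and Lemma 2.2, $\Lambda_B\sqcup(\Lambda_B+\epsilon)$ has a generating family linear at infinity.

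*Step 2: separating the two copies.* For $b\in B_2$ and $X\in T_{x_n}M$, let $X_i\in T_{x_i}M$ be the parallel transport of $X$ along the broken geodesic $b$. Put
$$\ell_b(X)=\big(\tfrac inX_i\big)_{i=1}^n\in T_bB.$$
This lifts $X$. By the first variation formula, it changes each $d(x_{i-1},x_i)$ at rate at most $|X|/n$.

Let $\beta\colon B\to[0,1]$ be supported in $B_2$ and equal to $1$ on $B_1$. Define
$$\tilde H_t(b,p,z)=\beta(b)\,H_t(x_n,\,p\circ\ell_b,\,z),\qquad\epsilon\le t\le10.$$
Its contact vector field grows at most linearly, so its flow is complete. We may cut it off away from the compact track of our Legendrian.

Over $B_1$ the flow fixes $\Lambda_B$ and moves $\Lambda_B+\epsilon$ vertically to $\Lambda_B+10$. Every trajectory has base velocity $-\beta\,\ell_b(\partial_pH_t)$, so it changes each $d(x_{i-1},x_i)$ by at most $R/n<1/2$. No trajectory starting outside $B_1$ can therefore reach $B_{1/2}$. By (Q2), we get a family $F$, linear at infinity, that generates $\Lambda_B\sqcup(\Lambda_B+10)$ over $B_{1/2}$.

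*Step 3: the obstruction vanishes.* The evenly subdivided geodesics from $x_0$ of length at most $d(x_0,x_\infty)$ form a closed $m$-disc $K\subset B_{1/2}$. The map $\kappa$ sends its interior diffeomorphically to $M\setminus\{x_\infty\}$, and sends $\partial K$ to $x_\infty$.

The cobordisms (1) form a bundle over $K$, which is necessarily trivial. Over $\partial K=S^{4k}$ the function $F$ is fibrewise Morse, with distinct critical values. It has one critical point for each sheet of $\Lambda$ over $x_\infty$. So (8) holds.

*Step 4: filling in.* Let $\Delta$ be a small disc about $x_\infty$, let $\Delta_j$ be the sheets of $\Lambda$ over it, and let $\Lambda_0=\Lambda\setminus\bigcup_j\operatorname{int}\Delta_j$. The restriction of $F$ to $\operatorname{int}K$, in the region $|F|<1$, generates $\Lambda$ over $M\setminus\{x_\infty\}$. Its negative Hessian bundle over $\partial\Delta_j$ is $\xi_j$.

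Orient $\Lambda_0$ as the zero set of $\partial_vF$. The local degree of $\pi$ near $\partial\Delta_j$ is then $(-1)^{i_j}$. The space $\Lambda_0$ is homotopy equivalent to a wedge of $4k$-spheres. Its group $\pi_{4k}$ is generated by the spheres $\partial\Delta_j$, each identified with $\partial\Delta$, subject to the single relation $\sum_j(-1)^{i_j}[\partial\Delta_j]=0$. By (8), some vector bundle on $\Lambda_0$ therefore restricts stably to $-\xi_j$ on every $\partial\Delta_j$.

Near the critical set, add to $F$ a nondegenerate quadratic form in new variables with this negative bundle. Also add a constant form with many squares of each sign. Over a collar of $\partial\Delta$, the $j$-th sheet is now a section $v_j(x)$ of nondegenerate critical points whose Hessians $Q_j(x)$ have stably trivial negative bundle. So the $Q_j$ extend over $\Delta$ as nondegenerate forms. By general position, the $v_j$ extend as disjoint sections.

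Let $z_j(x)$ be the height of $\Delta_j$. Near $v_j$, the function
$$z_j(x)+\tfrac12\,Q_j(x)\big(v-v_j(x)\big)$$
generates $\Delta_j$. Over the collar it has the same fibrewise 2-jet along $v_j$ as the stabilised $F$. Interpolating with a cutoff in $x$, and restricting to a neighbourhood of the critical set, gives a generating family for $\Lambda$. ∎
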